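\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Finiteness of singularities]{Finiteness of singularities for generic mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mean curvature flow of a generic closed embedded surface in $\R^3$ has only finitely many singular points during its whole lifetime. They occur at distinct times, and each is a round point or a nondegenerate neckpinch. The same holds for generic two-convex hypersurfaces in $\R^{n+1}$. We also prove that the flow of a generic mean convex hypersurface in $\R^{n+1}$ first becomes singular at a unique point, which is nondegenerate.
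\end{abstract}

\maketitle

\section{Introduction}

A closed embedded hypersurface moving by mean curvature becomes singular in finite time, and it can be continued as a weak flow until it disappears. Much is known about the shapes of the singularities. This paper is about their number.

A thin torus of revolution collapses onto a whole circle, and there are degenerate neckpinches whose curvature blows up faster than the Type I rate \cite{AV}. Such behavior is expected to be unstable: it is conjectured that a generic flow has only isolated, nondegenerate singularities (see \cite{CMP}, \cite{SX}). White showed that the singularities of mean convex flows are modeled on spheres and cylinders \cite{Wh}. The same is true for generic surfaces in $\R^3$,, by the work of Colding--Minicozzi \cite{CM1}, Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS}, \cite{CCS}, and Bamler--Kleiner \cite{BK}. Sun and Xue found the normal form of a cylindrical singularity, defined nondegeneracy, and studied the perturbation of an individual singularity \cite{SX}. Sun, Wang and Xue described the passage through a nondegenerate one \cite{SWX}. The closest result known to us is that of Sz\'ekelyhidi \cite{Sz}: for a generic surface in $\R^3$, the singularities \emph{at the first singular time} are spherical or nondegenerate.

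Our first result treats the first singular time in every dimension.

\noindent{\bf Theorem 3.1.} For a generic mean convex hypersurface in $\R^{n+1}$, the flow has a unique singular point at its first singular time, and this point is nondegenerate. In particular, the singularity is of Type I.

The second is the main result. It covers all times, and settles the conjecture in $\R^3$.

\noindent{\bf Theorem 4.1.} The flow of a generic closed embedded surface in $\R^3$ has finitely many singular points in spacetime. They occur at distinct times, and each is a round point or a nondegenerate neckpinch. The same is true for a generic two-convex hypersurface in $\R^{n+1}$.

The method resembles that of the generic uniqueness theorems of Coskunuzer and Etg\"u for the Plateau problem \cite{CE}. They use disjointness to trap all the minimizers of a curve in a ``lens'', of which only a part near the boundary needs to be controlled. Different curves of a family then give disjoint regions in a space of finite measure, and summing the measures shows that few curves are bad.

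Both steps have analogues here. By the avoidance principle, a nearby flow is trapped in the lens between two time translates of a given one. We use this lens only along the boundary of the cylindrical region, where the Gaussian weight makes its thickness negligible. This leads to a monotonicity formula for the difference of two flows. The formula shows that, in a suitable finite dimensional family, different bad initial data have their singularities in disjoint balls of the space of possible positions. The family has more dimensions than that space, so a summation argument applies.

To construct the family, we must steer the flow near a late singularity by changing the initial surface. Up to the first singular time this follows from classical backward uniqueness, as in the work of Herrero and Vel\'azquez on semilinear heat equations \cite{HV}. The main new step is a backward uniqueness theorem \emph{across} a neckpinch. It rests on the fact that $|X|^2$ is uniformly convex on the two caps which emerge from the singular point.

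Section 2 collects the results that we quote and constructs the lenses. Theorems 3.1 and 4.1 are proved in Sections 3 and 4. Section 5 contains further remarks.

\section{Preliminaries}

Initial hypersurfaces are smooth, closed and embedded in $\R^{n+1}$, $n\ge2$, and carry the $C^\infty$ topology. Those near $M$ are identified with functions $f\in C^\infty(M)$ by taking normal graphs. A property is \emph{generic} if it holds on a countable intersection of open dense sets. We write $M_t$ for the level set flow of $M$, $\Omega_t$ for the region it encloses, $g$ for its metric, and $\lambda_1\le\dots\le\lambda_n$ for its principal curvatures. The normal $\nu$ points outward and spheres have $H>0$. \emph{Mean convex} means $H>0$, and \emph{two-convex} means $\lambda_1+\lambda_2>0$.

The Jacobi equation and its adjoint are
\begin{equation}\label{jac}
\partial_t\zeta=\Delta\zeta+|A|^2\zeta,\qquad -\partial_t\varphi=\Delta\varphi+(|A|^2-H^2)\varphi .
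\end{equation}
While the flow is smooth, $\int_{M_t}\zeta\varphi$ is constant, and both equations have backward uniqueness. The functions $H$ and $2tH+\la X,\nu\ra$ are Jacobi fields, and $-\lambda_1$ is a subsolution of the Jacobi equation.

For $0\le k<n$ let $\Sigma=S\times\R^k$, where $S\subset\R^{n-k+1}$ is the sphere of radius $\varrho=\sqrt{2(n-k)}$. Every tangent flow of a mean convex flow is some $\Sigma$ with multiplicity one \cite{Wh}, \cite{HK}, and it is unique \cite{CM2}. The singular point is a \emph{round point} if $k=0$, and a \emph{neckpinch} if $k=1$.

Let $\NN$ denote either the set of two-convex hypersurfaces, or the set of surfaces in $\R^3$ all of whose singularities are multiplicity one round points or neckpinches. The latter set is dense among all surfaces by \cite{CCMS}, \cite{CCS}, \cite{BK}. It is open by the entropy gap of \cite{BW} and the upper semicontinuity of density.

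\begin{thm}[\cite{HK}, \cite{CHH}, \cite{CHHW}, \cite{HW1}]\label{structure}
Let $M\in\NN$. Its flow does not fatten and has only round points and neckpinches. The singular set is compact, and regular times are dense. If $M_j\to M$, the flows converge smoothly away from the singular set.

Near a singular point $H$ has a fixed sign. If regular points converge to it, then $|H|\to\infty$, and the flows rescaled by $|H|$ subconverge smoothly to a round $S^{n-1}\times\R$ or to a strictly convex flow. In particular $|\nabla^iA|\le C_i|H|^{i+1}$ and, for the normal with $H>0$, $\lambda_1\ge-o(H)$.
\end{thm}

We use coordinates $(\theta,y)$ on $\Sigma$. By the graph of $v$ we mean $\{((1+v)\theta,y)\}$. Let $\|\cdot\|$ and $\|\cdot\|_1$ be the $L^2$ and $H^1$ norms on $\Sigma$ with weight $e^{-|y|^2/4}$, and let $\|\cdot\|_{-1}$ be the dual norm of $\|\cdot\|_1$. Recall that $H^1\subset L^2$ is compact and that $\||y|\psi\|\le C\|\psi\|_1$. For an orthogonal projection $P$ of $\R^k$ put $h_P=|Py|^2-2\operatorname{rank}P$. Put $D_\tau=S\times\{|y|\le6\sqrt\tau\}$. Norms of functions defined on $D_\tau$ are taken there.

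\begin{thm}[\cite{SX}; \cite{Hu1} for $k=0$]\label{normal}
Suppose that the tangent flow at the origin at time $0$ is $\Sigma$, with multiplicity one. Then there are $P$ and $\vartheta\in(0,1)$ with the following property. For every $K$ and all large $\tau$, the part of $e^{\tau/2}M_{-e^{-\tau}}$ in the ball of radius $K\sqrt\tau$ is the graph of a function $v$, and
\[
\big\|1+v-\sqrt{1+|Py|^2/2\tau}\,\big\|_{C^1}\to0,\qquad \|v-h_P/4\tau\|_1=O(\tau^{-1-\vartheta}).
\]
\end{thm}

By interior estimates all derivatives of $v$ are bounded, and $\nabla v,\nabla^2v\to0$ uniformly. Write $w=v-h_P/4\tau$. Interpolating on unit balls and decreasing $\vartheta$, we get
\begin{equation}\label{rate}
\big\|(1+|y|)^3(|w|+|\nabla w|+|\nabla^2w|)\big\|=O(\tau^{-1-\vartheta}).
\end{equation}
The singular point is \emph{nondegenerate} if $P$ is the identity. This includes round points.

\begin{thm}[\cite{SX}, \cite{SWX}]\label{isolated}
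A nondegenerate singular point is isolated in spacetime and is of Type I.
\end{thm}

Let $\LL=\Delta_\Sigma-\frac12y\cdot\nabla_y+1$ and $G(v)=v^2/(2+2v)$. The equation of the rescaled flow can be written as
\begin{equation}\label{rmcf}
\partial_\tau v=\LL v-(1+2\Delta_S)G(v)+\alpha(v,\nabla v):\nabla^2v+\beta(v,\nabla v).
\end{equation}
Here $\alpha$ is smooth and vanishes to second order at $\nabla v=0$, and $\beta$ is a smooth multiple of $|\nabla_Sv|^2$. To see this, use
$(1+v)^{-2}\Delta_Sv=\Delta_S(v-2G(v))+2(1+v)^{-3}|\nabla_Sv|^2$ in the usual equation for radial graphs.

We also need a local unique continuation estimate.

\begin{lem}[\cite{EF}]\label{decay}
Let $\varphi$ be a smooth solution of a linear, uniformly parabolic backward equation with smooth coefficients on $B_2\times[0,1]$. If $\varphi(\cdot,0)=0$, then $|\varphi|\le Ce^{-1/Ct}\sup|\varphi|$ on $B_1\times(0,1]$. The constant depends only on ellipticity and on bounds for the coefficients and their derivatives.
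\end{lem}

Finally, we construct the lenses. Near regular points of $M_t$, nearby flows are normal graphs, and we call their graph functions \emph{heights}. Nearby flows may be translated in time. Combining time translation with a perturbation of the smooth part is an idea from \cite{HW1}.

\begin{lem}\label{lens}
Let $M\in\NN$ and $T\ge0$, or let $M$ be mean convex and $T$ its first singular time. There are $\eta,C>0$ and an open set $U$, containing the singular points at time $T$, with the following property. Let $s\in(T-\eta,T+\eta)$ be a regular time. Let $M'_t,M''_t$ be flows of the same class which are sufficiently close to $M_t$, depending on $s$. If their heights differ by at most $d$ at time $s$, then for $s\le t\le T+\eta$
\[
M''_t\cap U\subset\bigcup_{|t'-t|\le Cd}M'_{t'},
\]
and outside $U$ the heights differ by at most $Cd$.
\end{lem}

\begin{proof}
In the mean convex case, $\Omega'_{s+Cd}\subset\Omega''_s\subset\Omega'_{s-Cd}$, and the avoidance principle preserves these inclusions. So we may take $U=\R^{n+1}$.

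Let $M\in\NN$. By Theorem \ref{structure} we can choose $U'\Subset U$ and $\eta$ so that, for $|t-T|\le2\eta$, the singular points lie in a compact subset of $U'$, and $|H|\ge1$ with a fixed sign on each component of $\overline U$. Let $m$ and $m_0$ be the largest differences of heights on $\overline U\setminus U'$ and on $\partial U$ during $[s,T+\eta]$.

Take $\delta=C(d+m_0)$. On the parabolic boundary of $U\times[s,T+\eta]$, the region $\Omega''_t$ lies strictly between $\Omega'_{t-\delta}$ and $\Omega'_{t+\delta}$. By avoidance for weak flows \cite{HW2}, it lies between them throughout $U$. Hence $m\le C(d+m_0)$.

Outside $U'$ the difference of heights solves a linear parabolic equation with bounded coefficients. Let $\xi\geq 0$ be a cutoff equal to $1$ on $U'$ and to $0$ outside $U$. The barrier $e^{C(t-s)}\big(d+m\xi+Cm(t-s)\big)$ bounds the difference outside $U$ by $Cd+C\eta m$. In particular $m_0\le Cd+C\eta m$. The constants do not grow as $\eta$ decreases, so for small $\eta$ we get $m+m_0\le Cd$.
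\end{proof}

\section{Uniqueness of the first singularity}

In this section we prove the following theorem, by an argument that will also be used at later singular times.

\begin{thm}\label{first}
For a generic mean convex hypersurface in $\R^{n+1}$, the flow has a unique singular point at its first singular time, and this point is nondegenerate. In particular, the singularity is of Type I.
\end{thm}

\begin{defn}\label{access}
A time $T$ is \emph{accessible} for $M$ if there are regular times $s<T$, arbitrarily close to $T$, and linear maps $J_s:C^\infty(M)\to C^0(M_s)$ such that:
\begin{itemize}
\item[(A1)] Suppose $f_j,f_j'\to0$ smoothly, $\sigma_j\downarrow0$, and $(f_j'-f_j)/\sigma_j\to q\in C^\infty(M)$ uniformly. Then the differences of the heights of the two flows, divided by $\sigma_j$, converge smoothly for $t$ near $s$, and the limit at time $s$ is $J_sq$.
\item[(A2)] The image of $J_s$ is dense.
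\end{itemize}
\end{defn}

Call a time \emph{bad} if the flow has a degenerate singular point, or two singular points, at that time.

\begin{prop}\label{meager}
The set of $M\in\NN$ which have an accessible bad time is meager. So is the set of mean convex $M$ whose first singular time is accessible and bad.
\end{prop}

\begin{proof}[Proof of Theorem \ref{first}]
The first singular time is always accessible. Indeed, let $J_sq$ be the value at time $s$ of the Jacobi field with initial value $q$. Then (A1) is the usual linearization of a smooth flow. A measure annihilating the image of $J_s$ gives an adjoint solution which vanishes at time $0$, so the measure is zero by backward uniqueness. Now apply Proposition \ref{meager} and Theorem \ref{isolated}.
\end{proof}

We need some notation. The positive eigenspace $E_+$ of $\LL$ is spanned by $1$, the coordinates $\theta_a$, and the $y_i$. It has dimension $n+2$. The kernel of $\LL$ is spanned by the $\theta_ay_i$ and the $y_iy_l-2\delta_{il}$. Let $E_-$ be the negative eigenspace. Consider the symmetric operator
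\[
\mathcal K=-\tfrac14h_P(1+2\Delta_S).
\]
Choose coordinates which diagonalize $P$. The compression of $\mathcal K$ to $\ker\LL$ is then diagonal. It vanishes on $\theta_ay_i$, since $\Delta_S\theta_a=-\theta_a/2$. On $y_iy_l-2\delta_{il}$ it equals $-(P_{ii}+P_{ll})$, by the recursion for Hermite polynomials. Write $\ker\LL=E_0\oplus E_1$, where $E_0$ is the kernel of the compression. Put $E=E_+\oplus E_0$ and $\kappa=k-\operatorname{rank}P$. Then
\begin{equation}\label{dim}
\dim E=n+2+k(n+1-k)+\kappa(\kappa+1)/2.
\end{equation}
For $Z=Z_++Z_0+Z_1+Z_-$ define
\[
Q(Z)=\|Z_+\|^2+\|Z_0\|^2-\|Z_1\|^2-\|Z_-\|^2 .
\]
Let $\chi(y,\tau)$ be a standard cutoff, equal to $1$ for $|y|\le5\sqrt\tau-1$ and to $0$ for $|y|\ge5\sqrt\tau$. We consider solutions of \eqref{rmcf} on $D_\tau$ which satisfy
\begin{equation}\label{class}
-\tfrac12\le v\le4,\qquad|\nabla v|+|\nabla^2v|\le\eps,\qquad\big\|(1+|y|)^3(|w|+|\nabla w|)\big\|\le\eps/\tau .
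\end{equation}
For any $\eps>0$, this holds for large $\tau$ at every singular point in Theorem \ref{normal}.

\begin{lem}\label{mono}
There are $\eps,\tau_1,C>0$, depending only on $n$, with the following property. Let $v,v'$ solve \eqref{rmcf} and satisfy \eqref{class} for $\tau\ge\tau_0\ge\tau_1$, with projections $P,P'$ such that $|P-P'|\le\eps$. If $|v'-v|\le\delta e^\tau$ for $|y|\le5\sqrt\tau$, then
\[
Q\big(\chi(v'-v)\big)\le C\delta^2e^{-\tau_0}\qquad\text{at }\tau=\tau_0 .
\]
\end{lem}

Fix this $\eps$. A \emph{marking} of $M$ consists of a bad time $T$, of $r$ singular points $X_i$ at that time, and of orthonormal coordinates at each $X_i$. We require that either $r=2$, or $r=1$ and $X_1$ is degenerate. In these coordinates the tangent flow at $X_i$ must be the standard $S\times\R^{k_i}$, and $P_i$ must be the projection onto the first $k_i-\kappa_i$ variables.

We divide marked hypersurfaces into countably many \emph{classes} by fixing $r,k_i,\kappa_i$ and an integer $m$. The condition imposed by $m$ is that, for $\tau\ge m$, the rescaled flow at each $X_i$ is a graph satisfying \eqref{class} in the solid cylinder of radius $6\varrho$ over $|y|\le6\sqrt\tau$. Each class is a separable metrizable space.

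The \emph{position} of a marking is the list consisting of $T$, the points $X_i$, and the directions of the axes $\R^{k_i}$. Positions form a manifold of dimension
\[
N=1+\sum_i\big(n+1+k_i(n+1-k_i)\big).
\]
If $E^i$ is the space $E$ at $X_i$, then \eqref{dim} gives
\begin{equation}\label{count}
\sum_i\dim E^i-N=r-1+\sum_i\kappa_i(\kappa_i+1)/2\ \ge1 .
\end{equation}

\begin{lem}\label{sep}
Let $M$ be marked at an accessible time, as in Proposition \ref{meager}. There are a neighborhood $\OO$ of the marking in its class, a subspace $\WW\subset C^\infty(M)$ of dimension $\sum_i\dim E^i$, and $\eta\in(0,1)$ with the following property. If two members $f,f'$ of $\OO$ satisfy
\[
\operatorname{dist}_{C^0}(f'-f,\WW)\le\eta\|f'-f\|_{C^0},
\]
then their positions are at distance at least $\eta\|f'-f\|_{C^0}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{meager}]
Countably many of the neighborhoods $\OO$ cover all the markings in question, and we may assume that positions are bounded on each. It suffices to show that the hypersurfaces occurring in one $\OO$ form a nowhere dense set.

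Suppose that they are dense in an open set. This set contains a ball $B$ of some translate of $\WW$. For small $\lambda$, choose $c\lambda^{-\dim\WW}$ points of $B$ at mutual distances at least $2\lambda$. Approximate each of them within $\eta\lambda/2$ by a member of $\OO$. Lemma \ref{sep} applies to every pair, so the balls of radius $\eta\lambda/2$ around their positions are disjoint. These balls lie in a fixed region of finite volume. But their volumes add up to at least $c'\lambda^{N-\dim\WW}$, which is unbounded as $\lambda\to0$ by \eqref{count}.
\end{proof}

It remains to prove the two lemmas. The first is a quantitative relative of the Merle--Zaag lemma \cite{MZ}.

\begin{proof}[Proof of Lemma \ref{mono}]
The difference $z=v'-v$ solves $\partial_\tau z=\LL z+Bz$, where
\[
Bz=-(1+2\Delta_S)(\gamma z)+\alpha:\nabla^2z+b\cdot\nabla z+b_0z,\qquad\gamma=\int_0^1G'(v+uz)\,du .
\]
Since $1-2G'(v)=(1+v)^{-2}$, we have $\frac1{25}\le1-2\gamma\le4$. The structure of $\alpha$ and $\beta$ shows that
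\[
\omega:=|\alpha|+|\nabla\alpha|+|b|+|b_0|+|\nabla_S\gamma|\le C\eps\big(|\nabla v|+|\nabla v'|\big)+C\big(|\nabla_Sv|+|\nabla_Sv'|\big).
\]
Now $\nabla_Sv=\nabla_Sw$ and $G'(v)=v+O(v^2)$, and the same holds for $v'$. So for large $\tau$, \eqref{class} gives
\begin{equation}\label{coef}
\omega\le C\eps,\qquad\big\|(1+|y|)^3\big(\omega+|\gamma-h_P/4\tau|\big)\big\|\le C\eps/\tau .
\end{equation}
We cut off the coefficients between $|y|=5\sqrt\tau$ and $|y|=5\sqrt\tau+1$. All these bounds then hold on the whole of $\Sigma$.

The function $Z=\chi z$ solves $\partial_\tau Z=\LL Z+BZ+F$, where $F$ is supported on the support of $\nabla\chi$. After one integration by parts,
\[
\|F\|_{-1}\le C\tau^Ce^{-(5\sqrt\tau-1)^2/8}\,\delta e^\tau\le C\delta e^{-2\tau}.
\]

We use two estimates for $B$. First, for $\phi\in E_+\oplus\ker\LL$ and $\psi\in H^1$, integration by parts and \eqref{coef} give
\begin{equation}\label{low}
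|\la(B-\mathcal K/\tau)\psi,\phi\ra|+|\la(B-\mathcal K/\tau)\phi,\psi\ra|\le\frac{C\eps}{\tau}\|\phi\|\,\|\psi\|_1 .
\end{equation}
Second, for small $\eps$ and large $\tau$,
\begin{equation}\label{high}
\la(\LL+B)\psi,\psi\ra\le-c\|\psi\|_1^2\qquad\text{for }\psi\in E_-\cap H^1 .
\end{equation}
Indeed, up to an error $C\eps\|\psi\|_1^2$, the left side is
\[
-\int\big(|\nabla_y\psi|^2+(1-2\gamma)|\nabla_S\psi|^2-(1-\gamma)\psi^2\big)e^{-|y|^2/4}.
\]
If \eqref{high} failed as $\eps\to0$ and $\tau\to\infty$, we could take a weak limit of functions with $\|\psi\|_1=1$, while $\gamma\to0$ in measure. The limit would be nonzero, by uniform ellipticity and the compactness of $H^1\subset L^2$. By lower semicontinuity it would satisfy $\la\LL\psi,\psi\ra\ge0$, which is impossible in $E_-$.

Let $x_1=\|Z_+\|+\|Z_-\|_1$ and $x_2^2=\|Z_0\|^2+\|Z_1\|^2$. Pair the equation with $Z_++Z_0-Z_1-Z_-$, and note that $\la\mathcal K(Z_0+Z_1),Z_0-Z_1\ra\ge\|Z_1\|^2$. By \eqref{low} and \eqref{high},
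\[
\frac1{2\tau}\frac d{d\tau}(\tau Q)\ge cx_1^2+\frac{x_2^2}{2\tau}-\frac C\tau x_1(x_1+x_2)-\frac{C\eps}\tau(x_1+x_2)^2-C\|F\|_{-1}(x_1+x_2).
\]
For small $\eps$ and large $\tau$, the right side is at least $-C\tau\|F\|_{-1}^2$. Since $\|Z\|=O(1/\tau)$, we have $\tau Q\to0$. Integrating from $\tau_0$ to infinity proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sep}]
Take a time $s=T-e^{-\tau_0}$ as in Definition \ref{access}, with $\tau_0$ large. The constants $C$ below do not depend on $\tau_0$.

For $\phi=(\phi_i)\in\bigoplus E^i$, let $\zeta_\phi$ be the normal variation of $M_s$ which changes $v$ by $\chi\phi_i$ near $X_i$, and which vanishes elsewhere. Then $|\zeta_\phi|\le C\tau_0e^{-\tau_0/2}\|\phi\|\le\|\phi\|/4$. Also $Q(\chi^2\phi_i)\ge\frac34\|\phi_i\|^2$ for large $\tau_0$. By (A2), there is an injective linear map $\phi\mapsto q_\phi$ such that $J_sq_\phi$ is as close to $\zeta_\phi$ as we wish. We choose it so that $|J_sq_\phi|\le\|\phi\|/2$, and so that the variation $z_i$ of $v$ near $X_i$ induced by $J_sq_\phi$ satisfies
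\begin{equation}\label{target}
\max_iQ(\chi z_i)\ge\|\phi\|^2/4 .
\end{equation}
Let $\WW$ be its image.

Suppose that no $\OO$ and $\eta$ work. Then there are two sequences of marked hypersurfaces $f_j,f_j'$, both converging to the marked $M$, with the following properties. For $\sigma_j=\|f_j'-f_j\|_{C^0}>0$, the quotients $(f_j'-f_j)/\sigma_j$ converge to some $q_\phi\ne0$, and the two positions differ by $o(\sigma_j)$. Fix an index $i$ which attains the maximum in \eqref{target}.

Move both flows by rigid motions and time translations tending to the identity, so that their $i$-th marked points are at $(X_i,T)$ and their axes agree with that of $M$. We can arrange that the two motions differ by $o(\sigma_j)$, and that the first one matches the marked coordinates. The second flow then satisfies \eqref{class} with a projection $P_j'\to P_i$. The relative motion is $o(\sigma_j)$, so by (A1) the normalized differences of heights at time $s$ still converge to $J_sq_\phi$. In particular $(v_j'-v_j)/\sigma_j\to z_i$ at $\tau=\tau_0$.

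By Lemma \ref{lens}, near $X_i$ the second flow lies in the lens of time width $\delta_j=C\sigma_j\|\phi\|$ around the first. We claim that
\[
|v_j'-v_j|\le C\delta_je^\tau\qquad\text{for }\tau\ge\tau_0,\ |y|\le5\sqrt\tau .
\]
This is trivial if $\delta_je^\tau\ge1/10$. Otherwise, in this region the lens is swept out by the graphs of the first flow. Their rescaled speed is bounded, and the rescaled time width is at most $C\delta_je^\tau$. This proves the claim.

Now apply Lemma \ref{mono}, divide by $\sigma_j^2$, and let $j\to\infty$. We get $Q(\chi z_i)\le Ce^{-\tau_0}\|\phi\|^2$. For large $\tau_0$ this contradicts \eqref{target}.
\end{proof}

\section{Finiteness of singularities}

This section contains the proof of the main result.

\begin{thm}\label{main}
The flow of a generic closed embedded surface in $\R^3$ has finitely many singular points in spacetime. They occur at distinct times, and each is a round point or a nondegenerate neckpinch. The same is true for a generic two-convex hypersurface in $\R^{n+1}$.
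\end{thm}

The point is that nondegenerate singularities do not destroy accessibility.

\begin{prop}\label{through}
If $M\in\NN$ has no degenerate singular point before time $T$, then $T$ is accessible.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to work in $\NN$. By Proposition \ref{meager}, a generic $M\in\NN$ has no accessible bad time. Fix such an $M$. By Theorem \ref{isolated}, its degenerate singular points form a compact set. If this set were nonempty, its earliest time would be bad, and also accessible by Proposition \ref{through}. So every singular point is nondegenerate. The singular set is then compact and discrete, hence finite. Finally, every singular time is accessible, so none has two singular points.
\end{proof}

To prove the proposition, we first describe the flow just after a nondegenerate neckpinch. Place the neckpinch at the origin at time $0$, and choose the normal so that $H>0$ nearby. Write $\rho=|X|$ and $\ell=\log(1/\rho)$.

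\begin{lem}\label{caps}
For every $\epsilon>0$, the following hold in a spacetime neighborhood of the origin.
\begin{itemize}
\item[(a)] Where $-5\rho^2/\ell\le t\le\rho^2/8\ell$, the mean curvature is comparable to $\sqrt\ell/\rho$.
\item[(b)] For $t>0$, we have $\rho^2\ge t$ and $|\nabla^iA|\le C_i(\ell/\rho)^{i+1}$.
\item[(c)] For $t>0$, we have $tHA\ge-\epsilon g$.
\item[(d)] For $t>0$, we have $\nabla^2(\rho^2/2)\ge(1-\epsilon)g$.
\end{itemize}
\end{lem}

\begin{proof}
Dilate by $\sqrt\ell/\rho$ about a point of the axis at distance $\rho$ from the origin, and let $\rho\to0$. By Theorem \ref{normal}, at time $-6$ the dilated flows converge to a round cylinder which becomes extinct at time $1/4$. By Brakke's regularity theorem they converge smoothly at all times in $[-6,1/4)$. Comparison with spheres keeps other sheets away. This proves (a). Together with Theorem \ref{normal}, it also shows that in a fixed ball $B_{r_0}$
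\begin{equation}\label{typeI}
\sup|A|^2\le(1+o(1))/2|t|\qquad\text{as }t\uparrow0 .
\end{equation}

\noindent{\bf Claim.} Let $R$ be small and $L=\log(1/R)$. At the regular points of
$\mathcal P=\{\rho\le R,\ -R^2/L\le t\le R^2/40L\}$ we have
\begin{equation}\label{claim}
\lambda_1\ge-CH/L,\qquad|2tH+\la X,\nu\ra|\le R^2L^{-1-\vartheta/2}H .
\end{equation}

\noindent\emph{Proof of the Claim.}
Let $\zeta$ be either of the functions
\[
\zeta_1=(-\lambda_1-C_1H/L)^+,\qquad\zeta_2=R^{-2}|2tH+\la X,\nu\ra| .
\]
Both are subsolutions of the Jacobi equation. By Theorem \ref{structure}, $\zeta/H\to0$ at the origin, which is the only singular point in $\mathcal P$. So by the maximum principle for $\zeta/H$, it suffices to prove $\zeta\le L^{-1-\vartheta/2}H$ on the parabolic boundary of $\mathcal P$.

Start at time $-R^2$, where $\tau=2L$. On $D_\tau$, the rescaled second fundamental form is at least
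\[
-C(|\nabla v|^2+|\nabla^2v|)\ge-C(\tau^{-1}+|\nabla w|+|\nabla^2w|).
\]
So $R\zeta_1\le C(|\nabla w|+|\nabla^2w|)$ if $C_1$ is large. Also $R\zeta_2\le C|\partial_\tau v|$. Since $\LL h_P=0$, \eqref{rmcf} bounds this by
\[
C(1+|y|)(|w|+|\nabla w|+|\nabla^2w|)+C(1+|y|)^4\tau^{-2}.
\]
In both cases \eqref{rate} gives $\|R\zeta\|\le CL^{-1-\vartheta}$. In the rest of $B_{r_0}$ we have $R\zeta\le C(1+\rho/R)$, whose Gaussian norm there is $O(e^{-cL})$.

Apply Huisken's weighted monotonicity formula \cite{Hu2}, with a cutoff in $B_{r_0}$, centered at a point of $B_{2R}$ at time $-R^2/L$. In the rescaled variable $Y$ at time $-R^2$, the kernel is at most $Ce^{|Y|}e^{-|Y|^2/4}$, so the Cauchy--Schwarz inequality applies. By \eqref{typeI}, the potential $|A|^2$ contributes a factor $L^{1/2+o(1)}$. The cutoff error is $O(e^{-c/R^2})$. Since $H\ge c\sqrt L/R$ on $B_{2R}$ at time $-R^2/L$, we obtain
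\[
\zeta\le L^{-1-\vartheta+o(1)}H\qquad\text{on }B_{2R}\text{ at time }-R^2/L .
\]

Now consider the annulus $R/2\le\rho\le2R$ during the time interval of $\mathcal P$. By (a), $H$ is comparable to $\mu=\sqrt L/R$ there, and $\zeta\le CH$. Also $|y|/\rho=1+o(1)$ in unscaled coordinates. Coordinate functions solve the heat equation on the flow, so
\[
e^{C\mu^2(t+R^2/L)}\big(e^{\mu(R/2-|y|)}+e^{\mu(|y|-1.9R)}\big)
\]
is a supersolution of the Jacobi equation. It is at least $1$ on the sides of the annulus, and is $O(e^{-c\sqrt L})$ where $\rho=R$. Hence $\zeta\le(L^{-1-\vartheta+o(1)}+Ce^{-c\sqrt L})H$ where $\rho=R$. The claim follows.

The tangent flow is empty at positive times, so $\rho^2\ge t$. For a point with $t>0$, take the smallest $R$ such that the point lies in $\mathcal P$. We will use the identity $\nabla^2(\rho^2/2)=g-\la X,\nu\ra A$.

Suppose first that $\rho=R$. Then $H^2\le CL/R^2$ by (a), and $tH^2\le C$. By \eqref{claim}, $tH\lambda_1\ge-C/L$ and $|2tH+\la X,\nu\ra||A|\le CL^{-\vartheta/2}$. This gives (b), (c) and (d).

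Otherwise $t=R^2/40L$, and \eqref{claim} gives
\begin{equation}\label{star}
tH\le-\la X,\nu\ra\le3tH\qquad\text{on }M_t\cap B_R .
\end{equation}
So $H\le\rho/t\le40\ell/\rho$, which gives (b). By \eqref{star}, (d) follows from (c).

Suppose that $tH\lambda_1\le-\epsilon$ along a sequence of such points tending to the origin. By \eqref{claim}, $tH^2\ge cL$. Therefore $tH\ge cR$ and $1/H\le CR/L$. Since $\lambda_1<0$, the blow-up limit in Theorem \ref{structure} is a cylinder. So at distance $O(1/H)$ there is a point $X'$ of the same neck whose normal is $\nu'=-\nu+o(1)$. The neck does not meet $\partial B_R$, where $H\le C\sqrt L/R$, so $X'\in B_R$. Adding \eqref{star} at $X$ and at $X'$ gives
\[
cR\le-\la X,\nu\ra-\la X',\nu'\ra=o(R),
\]
a contradiction.
\end{proof}

Now suppose that $0$ is a singular time at which all singular points are nondegenerate, and that the flow is smooth on $(0,t_*]$. Let $\rho$ be the distance to the nearest neckpinch at time $0$, truncated at a small $r_0$. Away from the neckpinches the curvature is bounded for $t>0$. Since $|A|^2-H^2\le CH\max(-\lambda_1,0)$ near them, Lemma \ref{caps} lets us assume that
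\begin{equation}\label{global}
2HA\ge-\frac{g}{2t},\qquad|A|^2-H^2\le\frac1{10t}\qquad\text{on }M_t,\ 0<t\le t_* .
\end{equation}

The next proof uses logarithmic convexity \cite{AN}, \cite{EKPV}, with a weight modeled on that of \cite{ESS}.

\begin{lem}\label{bu}
Let $\varphi$ solve the adjoint equation in \eqref{jac} on $(0,t_*]$. Then $|\varphi|\le C\rho^{-1/4}$, and $\varphi$ extends smoothly to $t=0$ away from the neckpinches. If the extension vanishes at $t=0$, then $\varphi\equiv0$.
\end{lem}

\begin{proof}
By \eqref{global} and the maximum principle, $|\varphi|\le Ct^{-1/10}$. Where $t\le c\rho^2/\ell$, the flow has bounded geometry at scale $\rho/\sqrt\ell$, by Lemma \ref{caps}(a). Since $t^{-1/10}$ is square integrable, interior estimates give the extension, and $|\varphi|\le C(\ell/\rho^2)^{1/10}\le C\rho^{-1/4}$ there. The same bound is immediate where $t\ge c\rho^2/\ell$.

Assume that $\varphi(\cdot,0)=0$ but $\varphi\not\equiv0$. By classical backward uniqueness, $\varphi(\cdot,t)\not\equiv0$ for every $t>0$. Lemma \ref{decay}, applied at scale $c\rho/\sqrt\ell$, gives
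\begin{equation}\label{gauss}
|\varphi|\le Ct^{-1}\exp(-c\rho^2/\ell t).
\end{equation}
Where $\rho\ge r_0/4$, we also get $|\nabla\varphi|\le Ce^{-c/t}$.

\emph{Step 1: a convexity inequality.} A prime will denote $-\partial_t$ along the normal motion. Thus $g'=2HA$, and the area element grows at the rate $H^2$. For a weight $\Phi$ and a cutoff $\xi$, put
\[
u=\xi e^\Phi\varphi,\qquad V=|\nabla\Phi|^2+\Phi',\qquad\mathcal S=\Delta+V,\qquad\mathcal A=-2\nabla\Phi\cdot\nabla-\Delta\Phi .
\]
Then
\[
u'+\tfrac12H^2u=\mathcal Su+\mathcal Au+\mathcal E,\qquad\mathcal E=(|A|^2-\tfrac12H^2)u+e^\Phi(\xi'\varphi-2\nabla\xi\cdot\nabla\varphi-\varphi\Delta\xi).
\]
Let $I=\int u^2$ and $\mathcal D=\int u\,\mathcal Su$, with integrals over $M_t$. Integration by parts gives
\[
I'=2\mathcal D+2\int u\,\mathcal E,\qquad\mathcal D'=2\int\mathcal Su\,(\mathcal Su+\mathcal E)+\mathcal C,
\]
where
\begin{gather*}
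\mathcal C=\int(4\nabla^2\Phi+g')(\nabla u,\nabla u)+\Theta u^2,\\
\Theta=V'+2\nabla\Phi\cdot\nabla V-\Delta^2\Phi-\tfrac12\Delta H^2 .
\end{gather*}
The Cauchy--Schwarz inequality for $\mathcal Su+\mathcal E/2$ and $u$ yields
\begin{equation}\label{convex}
(\mathcal D/I)'\ge\Big(\mathcal C-\tfrac12\int\mathcal E^2\Big)\Big/I .
\end{equation}

\emph{Step 2: a lower bound.} Take $\Phi=0$ and $\xi=1$, and write $L=\log(1/t)$. By Lemma \ref{caps}(b), $|\nabla^iA|\le C(L/\sqrt t)^{i+1}$. By \eqref{global} and \eqref{convex}, the frequency $\mathcal F=-\mathcal D/I\ge0$ satisfies $\mathcal F'\le\mathcal F/2t+CL^4/t^2$. Hence $\mathcal F\le CL^4/t$. A second integration gives
\begin{equation}\label{lower}
\int_{M_t}\varphi^2\ge\exp(-CL^5).
\end{equation}
If there is no neckpinch, this already contradicts \eqref{gauss}. Otherwise, fix a spatial cutoff $\xi$ which equals $1$ where $\rho\le r_0/3$ and $0$ where $\rho\ge r_0/2$. By \eqref{gauss}, the bound \eqref{lower} also holds for $\xi\varphi$ when $t$ is small.

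\emph{Step 3: the weight.} Let $t_1$ be small, and now put $L=\log(1/t_1)$. On the interval $t_0=t_1^{7/6}\le t\le t_1$ take
\[
\Phi=b(t)\psi,\qquad\psi=\rho^{3/2},\qquad b(t)=L^3t^{-3/4}+t_1^{-3/4}\,t_1^{-(1-t/t_1)/8}.
\]
Then $0\le b'\le CLb/t$, $b''\ge0$ and $b\le2t^{-7/8}$. The cutoff terms in $\mathcal E$ are therefore $O(e^{-c/t})$. By Step 2, $\int\mathcal E^2\le CL^4t^{-2}I$.

Put $h=\Phi/\rho^2$ and $\Lambda=L/\rho$, so that $h\ge L\Lambda^2$ and $|\nabla^iA|\le C\Lambda^{i+1}$. We may assume that Lemma \ref{caps}(d) holds with $\epsilon=1/6$ on the support of $\xi$. It gives
\[
\nabla^2\Phi\ge\tfrac12hg,\qquad4\nabla^2\Phi+g'\ge hg,\qquad\Delta\rho\ge\frac2{3\rho}.
\]
Direct differentiation shows that
\begin{align*}
V'+2\nabla\Phi\cdot\nabla V={}&b''\psi+4bb'|\nabla\psi|^2+4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\\
&+2b'\psi'+b\psi''+4b^2\nabla\psi\cdot\nabla\psi'-b^2g'(\nabla\psi,\nabla\psi).
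\end{align*}
The first two terms are nonnegative, and the third is at least $2h|\nabla\Phi|^2$. For the others we use
\[
|\psi'|\le C\Lambda^2\psi,\qquad|\nabla\psi'|\le C\Lambda^3\psi,\qquad|\psi''|+|\Delta^2\psi|\le C\Lambda^4\psi .
\]
Since $\rho^2\ge t$, we find
\[
\Theta\ge2h|\nabla\Phi|^2-C\Phi\big(\Lambda^3|\nabla\Phi|+\Lambda^4+L\Lambda^2/t\big)\ge h|\nabla\Phi|^2-CL^6h/t .
\]
Next, $h\nabla\Phi=\frac32b^2\nabla\rho$ has divergence at least $b^2/\rho=h^2$. Expanding $\int h|\nabla u+u\nabla\Phi|^2\ge0$, we get
\[
\int h\big(|\nabla u|^2+|\nabla\Phi|^2u^2\big)\ge\int h^2u^2 .
\]
Consequently $\mathcal C\ge\int(h^2-CL^6h/t)u^2\ge-CL^{12}t^{-2}I$.

We have shown that $(\mathcal D/I)'\ge-CL^{12}/t^2$ and $(\log I)'=2\mathcal D/I+O(L^2/t)$. So on $[t_0,t_1]$ the function $\log I$ differs from a convex function by $O(L^{13})$. In particular
\begin{equation}\label{three}
\log I(t_1/2)\le\max\{\log I(t_0),\log I(t_1)\}+CL^{13}.
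\end{equation}
At both endpoints, $\Phi\le2L^3(\rho^2/t)^{3/4}$. By \eqref{gauss}, the right side of \eqref{three} is therefore at most $CL^{15}$. At time $t_1/2$ we have $\Phi\ge\frac12t_1^{-1/16}$, because $\rho^2\ge t$. By Step 2, the left side is at least $t_1^{-1/16}-CL^5$. This is impossible for small $t_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{through}]
Let $s<T$ be a regular time. There are finitely many singular points before time $s$. Call a Jacobi field on the regular part of the flow \emph{admissible} if $|\zeta|\le C(1+|H|)$. We will repeatedly use Huisken's bound $|M_t\cap B_r|\le Cr^n$.

\emph{An admissible field with zero initial value vanishes.} We argue by induction over the singular times. Translate one of them to $0$, and suppose that $\zeta=0$ for $t<0$. For $t>0$, Lemma \ref{caps}(b) gives $|\zeta|\le C\ell/\rho$. Interior estimates at scale $\rho/\sqrt\ell$ give $|\zeta|\le Ct(\ell/\rho)^3$ where $t\le c\rho^2/\ell$, and this bound follows from the previous one elsewhere. So $|\zeta|\le Ct^{1/4}(\ell/\rho)^{3/2}$, and $\int_{M_t}|\zeta|\le Ct^{1/4}$. On the other hand, by \eqref{global},
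\[
\frac d{dt}\int_{M_t}|\zeta|\le\int_{M_t}(|A|^2-H^2)|\zeta|\le\frac1{10t}\int_{M_t}|\zeta| .
\]
Thus $t^{-1/10}\int_{M_t}|\zeta|$ is nonincreasing and tends to zero as $t\downarrow0$. Hence $\zeta=0$ until the next singular time.

\emph{Proof of \textup{(A1)}.} Cover $[0,s]$ by finitely many intervals from Lemma \ref{lens}, which overlap at regular times. The lemma bounds the normalized differences of heights on compact subsets of the regular part. So they subconverge smoothly to a Jacobi field with initial value $q$. A time shift by $\delta$ moves a hypersurface by $\delta|H|$ to first order, so this field is admissible. By the previous step it is unique. We denote it by $Jq$. Uniqueness also shows that $J$ is linear and that the whole sequence converges.

Moreover, for a regular time $t'$ just before a singular time $T'$, Lemma \ref{lens} gives
\begin{equation}\label{apriori}
|Jq|\le C(1+|H|)\sup_{M_{t'}}|Jq|\qquad\text{on }[t',T'],
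\end{equation}
with $C$ independent of $t'$ and $q$.

\emph{Proof of \textup{(A2)}.} Density holds before the first singular time, as in the proof of Theorem \ref{first}. Again we use induction and translate a singular time to $0$. Assume that density holds at the regular times just before $0$. Let $s'>0$ precede the next singular time, and let a measure on $M_{s'}$ annihilate every $Jq$. The adjoint solution $\varphi$ with this final value satisfies $\int_{M_t}\varphi\,Jq=0$ for $0<t<s'$. By Lemmas \ref{caps} and \ref{bu}, $|\varphi\,Jq|\le C\rho^{-3/2}$, which is uniformly integrable. Letting $t\downarrow0$, we get
\[
\int_{M_0}\varphi\,Jq=0\qquad\text{for every }q,
\]
where the integral is over the regular part of $M_0$.

Let $\phi$ be smooth and compactly supported in that regular part. Transport it along the flow to regular times $t_j\uparrow0$. By the induction hypothesis, there are $q_j$ such that $Jq_j$ is within $1/j$ of $\phi$ at time $t_j$. By \eqref{apriori}, $|Jq_j|\le C(1+|H|)$ on $[t_j,0]$. Local parabolic estimates then show that $Jq_j\to\phi$ pointwise at time $0$. Dominated convergence gives $\int_{M_0}\varphi\phi=0$.

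Hence $\varphi$ vanishes at time $0$. By Lemma \ref{bu} and classical backward uniqueness, $\varphi\equiv0$. So the measure is zero, and density holds at time $s'$.
\end{proof}

\section{Further remarks}

The count \eqref{count} suggests that $r$ simultaneous singular points, with coranks $\kappa_i$, occur in codimension $r-1+\sum\kappa_i(\kappa_i+1)/2$. This is the familiar codimension for critical points of a function with a common critical value. For a generic two-convex hypersurface, Theorem \ref{main} says that the arrival time behaves like a Morse function with distinct critical values. The change of topology at each critical point is described in \cite{SWX}.

We do not prove finiteness at all times for general mean convex hypersurfaces when $n\ge3$. Section 3 applies to every cylinder, so what is missing is Proposition \ref{through} for $k\ge2$. In that case the flow is expected to open a hole whose rim is a sphere $S^{k-1}$. The function $|X|^2$ cannot be strictly convex along such a rim, so Lemma \ref{bu} would need a different weight.

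Finally, our results concern generic flows. They do not decide whether every flow in $\R^3$ has finitely many singular times.

\end{document}
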